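# The continuum limit of lattice QED on the three-torus at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all photon and fermion Schwinger functions of lattice QED₃ with Wilson fermions on a torus converge as the lattice spacing tends to zero. The charge, the real bare fermion mass and the number of four-component flavours are arbitrary, and the photon may be massive or massless. The renormalized partition function has a finite, positive limit. The limiting photon measure is singular with respect to the free one.

## 1. Introduction

### 1.1 Previous results

Dimock [1] posed the problem of controlling the partition function and the correlation functions of QED₃ on a torus as the lattice spacing tends to zero. The main theorems of [1] treat the first renormalization group step.

That program culminated in the ultraviolet stability theorem [2,3]. It states that, for positive fermion mass and sufficiently small charge, counterterms can be chosen so that the relative partition function has modulus between $1/2$ and $3/2$, uniformly in the spacing. To my knowledge this is the strongest previous result. Uniform bounds on correlation functions, and convergence of the partition function and the correlation functions, are left as future problems in [3]. For the two-dimensional model see [4,5].

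We solve these problems, with no smallness assumption.

### 1.2 The model

By scaling we take the torus to have side one. Let $N$ be odd and $\epsilon=1/N$. The lattice is $(\epsilon\mathbb Z/\mathbb Z)^3$, and lattice sums carry the weight $\epsilon^3$.

Let $\gamma_1,\dots,\gamma_4$ be Hermitian Dirac matrices acting on $\mathbb C^4\otimes\mathbb C^{N_f}$, and let $\gamma_5=\gamma_1\gamma_2\gamma_3\gamma_4$. As in [1], spinors are antiperiodic in all three directions. With $\tau_j\psi(x)=\psi(x+\epsilon\hat\jmath)$, the Wilson–Dirac operator with charge $g$ is

$$
D(A)=\frac1\epsilon\sum_{j=1}^3\Big(1-\frac{1-\gamma_j}2e^{ig\epsilon A_j}\tau_j-\frac{1+\gamma_j}2\tau_j^{-1}e^{-ig\epsilon A_j}\Big).
$$

We identify lattice fields with trigonometric polynomials. For the gauge field,

$$
A_j(x)=\sum_p\hat A_j(p)e^{ip\cdot(x+\epsilon\hat\jmath/2)},\qquad p\in2\pi\mathbb Z^3\cap(-\pi N,\pi N)^3 .
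$$

Spinors are expanded in $e_k=e^{ik\cdot x}$ with $k\in(2\pi\mathbb Z+\pi)^3\cap(-\pi N,\pi N]^3$. Lattice operators are extended by zero to the other modes.

Let $\hat p^2$ be the symbol of minus the lattice Laplacian. For photon mass $\mu>0$, the free measure $\nu_N^0$ is the centred Gaussian measure with covariance $\mathsf C_N(p)=(\hat p^2+\mu^2)^{-1}$. This is the Feynman gauge of [1].

For $\mu=0$ the nonzero modes have the same description, and $\hat A(0)$ is independent and uniform on $[-\pi/g,\pi/g]^3$. In this case put $\mathsf C_N(0)=1$. Then $\nu^0_N$ is the Gaussian measure with covariance $\mathsf C_N$, multiplied by a bounded, almost everywhere continuous function $\chi$ of $\hat A(0)$. For $\mu>0$ put $\chi=1$.

Integrating out the fermions with bare mass $m_N$ gives

$$
Z_N=\int\frac{\det(D(A)+m_N)}{\det(D(0)+m_N)}\,d\nu^0_N,\qquad d\nu_N=\frac1{Z_N}\frac{\det(D(A)+m_N)}{\det(D(0)+m_N)}\,d\nu_N^0,
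$$

$$
\Big\langle e^{A(J)}\prod_{a=1}^n\psi(f_a)\bar\psi(f'_a)\Big\rangle_N=\int e^{A(J)}\det\big[\langle f_a,(D(A)+m_N)^{-1}f'_b\rangle\big]_{a,b\le n}\,d\nu_N .\tag{1}
$$

Here $J$ is a complex vector field in the Sobolev space $\mathcal H^1$, and $f_a,f'_a$ are $L^2$ spinors. Write $\|f\|=\prod_a\|f_a\|_2\|f'_a\|_2$. The determinants defining $\nu_N$ are nonnegative by (2) below.

### 1.3 The result

**Theorem.** *Let $g>0$, $\mu\ge0$, $N_f\ge1$, and let $m_N\to m$ be any convergent real sequence. As $N\to\infty$ through the odd integers, the following hold.*

**(a)** *Every Schwinger function (1) converges, and is bounded by $C_n\|f\|\exp(C\|J\|_{\mathcal H^1}^2)$ uniformly for large $N$. All derivatives in $J$ also converge.*

**(b)** *With the vacuum counterterm $\mathcal E_N$ given by the Gaussian formula (17), $e^{\mathcal E_N}Z_N$ converges to a limit in $(0,\infty)$.*

**(c)** *The measures $\nu_N$ converge weakly on $\mathcal H^{-1}$. The limit is absolutely continuous with respect to the Gaussian measure of covariance $(\mathsf C_\infty^{-1}+\Pi_\infty)^{-1}$, where $\Pi_\infty$ is the one-loop polarization of Lemma 3. It is singular with respect to the free photon measure.*

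No subsequence is taken, and no divergent mass counterterm is needed. Negative bare masses are allowed. This matters because the Wilson term shifts the mass by a finite multiple of $g^2$.

We use Wilson parameter $r=1$, as in [2,3]. We do not treat the values $r<1$ also allowed in [1], or the infinite-volume limit. Our gauge fixing and vacuum counterterm differ from those of [2].

### 1.4 Method and credits

The proof uses no renormalization group transformation or cluster expansion. It has three parts.

1. Gaussian domination controls large fields in the *interacting* measure (§3). This combines ideas of Fröhlich–Simon–Spencer [6], the diamagnetic inequality of Brydges–Fröhlich–Seiler [7], and Lüscher's transfer matrix [8] in its twisted-mass form [9].
2. A paracontrolled resolvent formula, in the spirit of [10,11], and a Ward identity bound the gradient of the effective action (§§5–7).
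3. The Maurey–Pisier rotation argument [12] turns this bound into integrability (§8).

The use of regularized determinants follows Seiler [13]. We use the fact that $X\mapsto\det_8(1+X)$ is entire on the Schatten class $\mathcal S_8$ and vanishes exactly when $1+X$ is not invertible [14].

From Gaussian analysis [15] we use the Poincaré inequality, the bound $\|X\|_{L^q}\le q\|X\|_{L^2}$ in the second Wiener chaos, and the Feldman–Hájek theorem.

## 2. Notation

Constants $C,c>0$ do not depend on $N$. We take $N\ge3$ so large that $|m_N|<N$, and write $\langle p\rangle=1+|p|$. Put

$$
H(A)=-i\gamma_5(D(A)+m_N)=\text{const}+\epsilon^{-1}\sum_j(I_j^++I_j^-),
$$

$$
I_j^+=c_j^+e^{ig\epsilon A_j}\tau_j,\qquad I_j^-=c_j^-\tau_j^{-1}e^{-ig\epsilon A_j},\qquad c_j^\pm=\tfrac i2\gamma_5(1\mp\gamma_j).
$$

For real $A$, the operator $H(A)$ is anti-Hermitian and anticommutes with $\gamma_4\gamma_5$. Its spectrum is therefore imaginary and symmetric about zero. Hence

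$$
\det(D(A)+m_N+it\gamma_5)=\det(H(A)+t)\ge0\qquad(t\ge0).\tag{2}
$$

This determinant is gauge invariant and is positive at $A=0$. It is even in $A$, by charge conjugation $\gamma_j\mapsto-\gamma_j^T$, $\gamma_5\mapsto\gamma_5^T$.

For $s\ge1$ write $S_s(A)=(H(A)+s)^{-1}$, $H_0=H(0)$ and $G_s=S_s(0)$. For real $A$ we have $\|S_s(A)\|_{2\to2}\le1/s$. The symbol of $H_0$ is

$$
H_0(k)=-i\gamma_5\Big(m_N+\epsilon^{-1}\sum_j(1-\cos\epsilon k_j+i\gamma_j\sin\epsilon k_j)\Big).
$$

Let $|k|$ denote the distance from $k$ to $2\pi N\mathbb Z^3$. Then

$$
|\partial^nH_0|\le C\epsilon^{n-1}\ \ (n\ge1),\qquad|G_s(k)|\le\frac C{|k|+s},\qquad\gamma_5H_0(k)\gamma_5=H_0(-k).\tag{3}
$$

Expand $H(zA)=H_0+zU+z^2U_2+U_3(z)$, where $U_3(z)=O(z^3)$. Explicitly,

$$
Ue_k=g\sum_{p,j}\hat A_j(p)\,\partial_jH_0(k+\tfrac p2)\,e_{k+p},\qquad U_2=-\frac{g^2\epsilon}2\sum_j\big(c_j^+A_j^2\tau_j+c_j^-\tau_j^{-1}A_j^2\big).\tag{4}
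$$

Let $\|B\|_*=\max(\|B\|_{1\to1},\|B\|_{\infty\to\infty})$. This norm dominates the operator norm on every lattice $L^q$ space. We use the following multiplier bound.

**(M)** Let $1\le\lambda\le2N$. If a symbol $a$ is supported in $|k|\le C\lambda$ and satisfies $|\partial^na|\le b\lambda^{-n}$ for $n\le4$, then its operator has $\|\cdot\|_*\le Cb$.

Indeed, integration by parts bounds its kernel on $\epsilon\mathbb Z^3$ by $Cb\lambda^3(1+\lambda|x|)^{-4}$, and the torus kernel is the periodization or antiperiodization of this kernel.

The letters $\lambda,\lambda',\eta,L,\sigma$ denote dyadic numbers $\ge1$. Fix a smooth radial function $\varphi$ that equals $1$ on $|k|\le1$ and $0$ on $|k|\ge2$. Let $E_\lambda$ be the multiplier $\varphi(k/\lambda)$ if $\lambda\le N$, and the identity if $\lambda>N$. The kernel bound gives Bernstein's inequality

$$
\|E_\lambda\|_{q\to q'}\le C\lambda^{3(1/q-1/q')}\qquad(q\le q').
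$$

Fix $\kappa=1/2000$ and define

$$
R(A)=1+\sup_\lambda\lambda^{-1/2-\kappa}\|E_\lambda A\|_\infty .
$$

Since $E_\lambda UE_\lambda$ is unchanged when $A$ is replaced by $E_{4\lambda}A$, we have

$$
\|E_\lambda UE_\lambda\|_*\le CR\lambda^{1/2+\kappa},\qquad\|A\|_\infty\le CRN^{1/2+\kappa},\qquad\|A\|_{\mathcal H^{-1}}\le CR.\tag{5}
$$

## 3. Gaussian domination

**Lemma 1.** *For $t\ge0$ and every real lattice field $a$,*

$$
\det(H(a)+t)\le\det(H_0+t),\qquad\mathcal Z(a):=\int\det(H(A+a)+t)\,d\nu_N^0(A)\le\mathcal Z(0).
$$

*Proof. Step 1: the fermion transfer matrix.* Slice the lattice along $x_3=n\epsilon$, and split spinors according to $\gamma_3=\pm1$. On slice $n$, put $\phi_n=A_3$, $\mathbf A_n=(A_1,A_2)$ and $u_n=e^{ig\epsilon\phi_n}$.

On that slice, the two components of $\epsilon(D+m_N+it\gamma_5)\psi$ are

$$
b_n\psi_n^++d_n\psi_n^--u_{n-1}^*\psi^+_{n-1},\qquad-d_n^*\psi_n^++b_n\psi_n^--u_n\psi^-_{n+1}.
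$$

Here $b_n$ is $1+\epsilon m_N$ plus the nonnegative Wilson term of the slice, so $b_n>0$. The block $d_n$ comes from the terms containing $\gamma_1,\gamma_2,\gamma_5$, which are anti-Hermitian and anticommute with $\gamma_3$. Both $b_n$ and $d_n$ depend only on $\mathbf A_n$.

Put $v_n=(u_{n-1}^*\psi_{n-1}^+,\psi_n^-)$. The two components can then be written as

$$
\begin{pmatrix}b_n&0\\-d_n^*&-1\end{pmatrix}(u_nv_{n+1}-T_nv_n),\qquad T_n=\begin{pmatrix}b_n^{-1}&-b_n^{-1}d_n\\-d_n^*b_n^{-1}&b_n+d_n^*b_n^{-1}d_n\end{pmatrix}>0 .
$$

Take determinants, using $v_N=-v_0$ and $\det(1+X)=\operatorname{Tr}\wedge X$ on the exterior algebra $\mathcal F$. Up to a sign independent of $A$,

$$
\det(H(A)+t)=\operatorname{Tr}_{\mathcal F}\prod_{n=N-1}^{0}\mathcal U(\phi_n)\mathcal T(\mathbf A_n).
$$

Here $\mathcal T=\det b\cdot\wedge T$ is positive. The map $\phi\mapsto\mathcal U(\phi)=\det(u|_{\gamma_3=-1})\cdot\wedge u^*$ is a unitary representation of $\mathbb R^{N^2}$. Evaluation at $A=0$ shows that the sign is $+$.

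*Step 2: the photon transfer matrix.* Suppose $\mu>0$. The determinant does not depend on the longitudinal part of $A$. We may therefore replace $\nu_N^0$ by the Gaussian measure with action $\frac12\|dA\|^2+\frac{\mu^2}2\|A\|^2$, because the remaining part of $A$ has the same law under both.

Let $\mathcal A(\mathbf A)$ be the part of this action that involves only the components $A_1,A_2$ in one slice. On $L^2(d\mathbf A)\otimes\mathcal F$ define

$$
\mathcal Y_n=e^{-\mathcal A(\mathbf A)}\mathcal T(\mathbf A+\mathbf a_n),\qquad\mathcal X=\mathcal K\int e^{-\epsilon^3\mu^2|\phi|^2/2}\,\big(\mathrm{shift}_{\epsilon\nabla\phi}\otimes\mathcal U(\phi)\big)\,d\phi .
$$

Here $\mathcal K$ is convolution with $e^{-\epsilon|\mathbf A|^2/2}$, and $|\cdot|$ is the unweighted Euclidean norm.

A Gaussian average of a unitary representation of $\mathbb R^{N^2}$ is positive, by the spectral theorem. This average commutes with $\mathcal K\ge0$. Hence $0\le\mathcal X\le C_N\mathcal K$, and $\mathcal X$ commutes with every $\mathcal U(\phi)$. The operator $\mathcal K^{1/2}e^{-\mathcal A/2}$ is Hilbert–Schmidt, so $\mathcal X^{1/2}\mathcal Y_n\mathcal X^{1/2}$ is positive and trace class.

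Hölder's inequality for traces now gives, with a normalization constant $c_N>0$,

$$
\mathcal Z(a)=c_N\operatorname{Tr}\prod_n\mathcal U(a_{3,n})\,\mathcal X^{1/2}\mathcal Y_n\mathcal X^{1/2}\le\prod_n\mathcal Z(a^{(n)})^{1/N}.
$$

The field $a^{(n)}$ has third component zero, and its other components equal $\mathbf a_n$ in every slice. Repeat the argument in directions $2$ and $1$. A component that is zero stays zero, so $\mathcal Z(a)\le\mathcal Z(0)$.

Omitting the photon integration proves the first inequality of the lemma.

For $\mu=0$, let $\mu\downarrow0$ at fixed $N$. The determinant is $2\pi/g$-periodic in each component of $\hat A(0)$, and the law of $\hat A(0)$ modulo these periods tends to the uniform law. ∎

**Corollary 2.** *Let $\nu_{N,t}$ be the probability measure proportional to $\det(H(A)+t)\,d\nu^0_N$. Then $\nu_{N,t}(R>u)\le Ce^{-cu^2}$, uniformly in $N$ and $t\ge0$.*

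*Proof.* A Gaussian translation and Lemma 1 give, for real $J$,

$$
\int e^{A(J)}d\nu_{N,t}=e^{(J,\mathsf C_NJ)/2}\,\frac{\mathcal Z(\mathsf C_NJ)}{\mathcal Z(0)}\le e^{(J,\mathsf C_NJ)/2}.
$$

If $\mu=0$ we take $J$ of mean zero; the constant mode is then bounded by construction.

It follows that $\|E_\lambda A(x)\|_{L^q(\nu_{N,t})}\le C\sqrt{q\lambda}$. Bernstein's inequality gives $\|E_\lambda A\|_\infty\le C\lambda^{3/q}\|E_\lambda A\|_q$. Thus, for $q\ge6/\kappa$,

$$
\|R\|_{L^q(\nu_{N,t})}\le1+C\sqrt q\sum_\lambda\lambda^{3/q-\kappa}\le C\sqrt q .
$$

Markov's inequality finishes the proof. ∎

## 4. The determinant and its quadratic part

For real $A$ and $0\le t\le1$ define

$$
F_s(A)=\operatorname{Tr}\big(S_s(A)^8-G_s^8\big),\qquad V_t=\int_1^\infty(s-t)^7F_s\,ds,\qquad\mathcal D_t={\det}_8\big(1-(1-t)S_1\big).
$$

By the symmetry of the spectrum, $F_s$ is real and $\mathcal D_t\ge0$. The function $F_s$ is gauge invariant and even in $A$.

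At fixed $N$, the function $\ell(s)=\log[\det(H(A)+s)/\det(H_0+s)]$ is analytic at infinity and vanishes there. Also $\ell^{(8)}(s)=-7!\,F_s$. Hence

$$
\ell(t)=-\int_t^\infty(s-t)^7F_s\,ds\qquad(t>0),
$$

so $-V_t$ is the Taylor polynomial of $\ell$ of degree seven at $t=1$. By the definition of $\det_8$, and by continuity at $t=0$,

$$
\frac{\det(H(A)+t)}{\det(H_0+t)}=\frac{\mathcal D_t(A)}{\mathcal D_t(0)}\,e^{-V_t(A)}.\tag{6}
$$

Write $F_s^{(2)}(A)=\frac12(A,\pi_sA)$ for the quadratic Taylor term of $F_s$ at $A=0$. The quadratic term of $V_1$ is then $\frac12(A,\Pi_NA)$, where

$$
\Pi_N=\int_1^\infty(s-1)^7\pi_s\,ds .
$$

From now on, $\sigma=\sigma(s)$ is the dyadic number with $\sigma\le\min(s,N)<2\sigma$.

**Lemma 3.** *The matrices $\pi_s(p)$ are real, symmetric and even in $p$. They converge as $N\to\infty$, and*

$$
s^7|\pi_s(p)|\le C\min(1,\langle p\rangle^2s^{-2}).\tag{7}
$$

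*Moreover $0\le\Pi_N(p)\le C\langle p\rangle$ and $\Pi_N(p)\to\Pi_\infty(p)$. Finally, $|p|^{-1}\operatorname{tr}\Pi_\infty(p)\to N_fg^2/4$ as $|p|\to\infty$.*

*Proof.* The quadratic term of $\ell(s)$ is $\operatorname{Tr}G_sU_2-\frac12\operatorname{Tr}(G_sU)^2$. By (4),

$$
\pi_{s,jl}(p)=\frac{g^2}{7!}\sum_k\partial_s^8\operatorname{tr}\Big[G_s(k)\,\partial_jH_0(k+\tfrac p2)\,G_s(k+p)\,\partial_lH_0(k+\tfrac p2)-\delta_{jl}G_s(k)\,\partial_j^2H_0(k)\Big].
$$

This formula defines $\pi_s(p)$ for all real $p$. It is even, by (3) and the substitution $k\mapsto-k$. At lattice momenta, cyclicity of the trace gives $\pi_s(p)=\pi_s(-p)^T$. So $\pi_s(p)$ is symmetric. It is also Hermitian, being the symbol of a real quadratic form.

After differentiation in $s$, the first term contains ten propagators and the second contains nine. By (3),

$$
|\pi_s(p)|\le C\sigma^3(s^{-10}+\epsilon s^{-9})\le Cs^{-7}.
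$$

As $N\to\infty$, the first sum converges by dominated convergence and the second tends to zero.

Each derivative in $p$ costs a factor $C\max(s^{-1},\epsilon)\le C/\sigma$. By evenness,

$$
|\pi_s(p)-\pi_s(0)|\le C|p|^2s^{-9}.
$$

A field with momentum $\pm2\pi\hat\jmath$ and only a $j$-component is pure gauge. So the $j$th column of $\pi_s(2\pi\hat\jmath)$ vanishes, and therefore $|\pi_s(0)|\le Cs^{-9}$. This proves (7).

Integrating (7) gives the bound on $\Pi_N$ and its convergence. Lemma 1 gives $V_1\ge0=V_1(0)$, so $\Pi_N\ge0$.

For the last claim put $a=s^2+m^2$, $d=k^2+a$ and $d'=(k+p)^2+a$. At $N=\infty$ the Dirac trace gives

$$
\operatorname{tr}\pi_s(p)=-\frac{4N_fg^2}{7!}\sum_k\partial_s^8\Big[\frac1{2d}+\frac1{2d'}+\frac{2a-p^2/2}{dd'}\Big].
$$

Set $s=x|p|$ and rescale $k$ by $|p|$. For fixed $x>0$ this is a Riemann sum of a smooth function that is $O(\langle k\rangle^{-10})$. The integrals of the first two terms vanish. For a unit vector $\mathbf n$,

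$$
\int\frac{d^3k}{(2\pi)^3}\,\frac1{(k^2+x^2)((k+\mathbf n)^2+x^2)}=\frac1{4\pi}\arctan\frac1{2x}.
$$

Hence $|p|^7\operatorname{tr}\pi_{x|p|}(p)\to g^2b^{(8)}(x)/7!$, where

$$
b(x)=\frac{N_f}\pi\Big[x+\big(\tfrac12-2x^2\big)\arctan\frac1{2x}\Big].
$$

The function $b$ is analytic at infinity and vanishes there. By (7) and dominated convergence,

$$
\frac{\operatorname{tr}\Pi_\infty(p)}{|p|}\to\frac{g^2}{7!}\int_0^\infty x^7b^{(8)}(x)\,dx=g^2b(0+)=\frac{N_fg^2}4.\qquad∎
$$

## 5. Gaussian estimates

Let $\xi$ be a real vector white noise on the torus, with probability $\mathbb P$ and expectation $\mathbb E$. We couple all the lattices by setting $\hat A_N(p)=\mathsf K_N(p)^{1/2}\hat\xi(p)$.

Call the sequence $A_N$ *admissible* if:

- $\mathsf K_N(p)$ is real, symmetric and even, with $0\le\mathsf K_N(p)\le C\langle p\rangle^{-2}$;
- $\mathsf K_N(p)$ converges for each $p$;
- $\sup_{|p|\ge\delta N}|\hat p^2\mathsf K_N(p)-1|\to0$ for each $\delta>0$.

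Call it *null* if, in addition, $\mathsf K_N(p)\to0$ for each $p$. By Lemma 3 the choice

$$
\mathsf K_N=(\mathsf C_N^{-1}+\Pi_N)^{-1}\tag{8}
$$

is admissible. For any admissible sequence, the proof of Corollary 2 gives $\mathbb P(R>u)\le Ce^{-cu^2}$.

Put $X_L=UG_1(1-E_L)U$. For a constant $C_0$ fixed below, let $\Theta(A)$ be the least dyadic number $\Theta\ge8$ such that, for all $\lambda$ and $L$,

$$
\|E_\lambda X_LE_\lambda\|_*\le C_0\ \text{ if }L\ge\Theta\lambda^8,\qquad\|E_\lambda U_2E_\lambda\|_*\le C_0\ \text{ if }N\ge\Theta\lambda^8.\tag{9}
$$

It is finite, because $X_L=0$ for $L>N$. Set $M(A)=R(A)\Theta(A)^\kappa$.

**Lemma 4.** *Let $A_N$ be admissible.*

*(i) If $C_0$ is large enough, then $\mathbb P(\Theta>u)\le Ce^{-cu^{1/4}}$. In particular, every moment of $M$ is bounded uniformly in $N$.*

*(ii) For fixed $s\ge1$, every Fourier matrix element of $U$, $U_2$ and $UG_sU$ converges in $L^2(\mathbb P)$. For a null sequence, in this sense $U\to0$ and $U_2-UG_sU\to-i\gamma_5\,\delta m$. Here $\delta m$ is a real constant independent of $s$.*

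*Proof.* Let $\Phi$ be a multiplier. By (4), $\langle e_{k'},U\Phi Ue_k\rangle$ is a quadratic form in $\xi$. By Wick's formula its variance is at most

$$
C\sum_{p+p'\equiv k'-k}\langle p\rangle^{-2}\langle p'\rangle^{-2}|\Phi(k+p)|^2,\tag{10}
$$

where $\equiv$ is congruence modulo $2\pi N$. The mean $\mathbb E[U\Phi U]$ is the multiplier

$$
\Sigma(k)=g^2\sum_{p,j,l}\mathsf K_{N,jl}(p)\,\partial_jH_0(k+\tfrac p2)\,\Phi(k+p)\,\partial_lH_0(k+\tfrac p2).\tag{11}
$$

For fixed $k,s$ and $p\ne0$ we have

$$
\partial_jH_0(k+\tfrac p2)=\gamma_5\gamma_j+O(\epsilon|p|),\qquad G_s(k+p)=(\gamma_5\gamma\cdot p)^{-1}+O(|p|^{-2}+\epsilon).
$$

So for $\Phi=G_s$ the leading part of the summand in (11) is odd in $p$. After pairing $p$ with $-p$, the summand is

$$
O\big(\langle p\rangle^{-4}+\epsilon\langle p\rangle^{-2}\big).\tag{12}
$$

(i) Take $\Phi=G_1(1-E_L)$ with $8\lambda^8\le L\le N$, and let $|k|,|k'|\le2\lambda$.

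The cutoff is even, so (12) gives $|\Sigma(0)|\le C$. Differentiating (11) gives

$$
|\nabla\Sigma(k)|\le C\sum_{|p|\ge L/2}|p|^{-4}\le C/L.
$$

Summing over the $O(\lambda^3)$ modes, we obtain $\|E_\lambda\mathbb E[X_L]E_\lambda\|_*\le C+C\lambda^4/L\le C$.

By (10), each of the $O(\lambda^6)$ matrix elements has variance at most $CL^{-3}$. Therefore, for $q\ge2$,

$$
\big\|\,\|E_\lambda(X_L-\mathbb EX_L)E_\lambda\|_*\big\|_{L^q(\mathbb P)}\le Cq\lambda^6L^{-3/2}\le CqL^{-1/4}.
$$

For $U_2$ we have $\|\mathbb EU_2\|_*\le C\epsilon\sum_p\langle p\rangle^{-2}\le C$. Its matrix elements have variance at most $C\epsilon^2$, since $\sum_p\langle p\rangle^{-4}<\infty$. So the corresponding fluctuation bound is $Cq\lambda^6/N\le CqN^{-1/4}$ when $N\ge\lambda^8$.

Choose $C_0$ to exceed both bounds on the means by $1$. Each individual inequality in (9) then fails with probability at most $Ce^{-cL^{1/4}}$ or $Ce^{-cN^{1/4}}$, respectively. A union bound proves (i).

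(ii) The claim for $U$ follows directly from (4).

The centred matrix elements of $UG_sU$ converge term by term. By (10), the terms with $|p|>L$ contribute variance $O(L^{-3})$, uniformly in $N$. So these elements converge in $L^2(\mathbb P)$.

For the mean, split (11) into three regions.

- The region $|p|\le1/\delta$ gives a finite sum, which converges. For a null sequence its limit is zero.
- The region $1/\delta<|p|<\delta N$ contributes $O(\delta)$, by (12).
- In the region $|p|\ge\delta N$, put $y=\epsilon p$. The sum is a Riemann sum, with limit

$$
-i\gamma_5g^2\int_{[-\pi,\pi]^3,\ |y|\ge\delta}\frac{d^3y}{(2\pi)^3}\,\frac1{2w}\sum_jd_j\,(w+i\gamma\cdot\sin y)^{-1}d_j .
$$

Here $w=\sum_j(1-\cos y_j)$ and $d_j=\sin(y_j/2)+i\gamma_j\cos(y_j/2)$. The integrand is a real linear combination of $1,i\gamma_1,i\gamma_2,i\gamma_3$, and the last three coefficients are odd in $y$. So the integral is a real scalar, independent of $k$ and $s$. Now let $\delta\to0$.

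Finally, the fluctuations of $U_2$ tend to zero. The same splitting shows that $\epsilon\,\mathbb EA_j(x)^2$ converges. Since $c_j^++c_j^-=i\gamma_5$, the operator $U_2$ tends to a real multiple of $-i\gamma_5$. ∎

## 6. The resolvent

The next lemma is deterministic.

**Lemma 5.** *There is $c_0>0$ with the following property. Let $A$ be real, $s\ge1$, and $0\le\theta=1/q-1/q'\le1/8$.*

*(i) If $z\in\mathbb C$ and $|z|M(A)\le c_0\sigma^{2/5}$, then $H(zA)+s$ is invertible and*

$$
\|S_s(zA)\|_{q\to q'}\le Cs^{-1}\sigma^{3\theta}.
$$

*(ii) In all cases, $\|S_s(A)\|_{q\to q'}\le CM^8s^{-1}\sigma^{3\theta}$. Consequently $\|S_1(A)\|_{\mathcal S_8}^8\le CM^{64}$.*

*Proof.* Write $G=G_s$. Put $P_\sigma=E_\sigma$, and $P_\lambda=E_\lambda-E_{\lambda/2}$ for $\lambda>\sigma$. These operators sum to $1$, vanish for $\lambda>2N$, and overlap only their neighbours. By (3) and (M),

$$
\|P_\lambda G\|_*\le C/(\lambda+s).
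$$

Split $U=U^\uparrow+U^\downarrow$, where $U^\uparrow=\sum_{\lambda>\lambda'}P_\lambda UP_{\lambda'}$. Write $\bar\lambda=\max(\lambda,\lambda')$.

By (5), the blocks $P_\lambda U^\uparrow P_{\lambda'}$ and $P_\lambda U^\downarrow P_{\lambda'}$ have $\|\cdot\|_*\le CR\bar\lambda^{1/2+\kappa}$. The first vanishes unless $\lambda'\le4\lambda$, and the second vanishes unless $\lambda\le4\lambda'$.

*Step 1: the second-order terms.* Put $T=U^\downarrow GU^\uparrow$ and $U'=z^2U_2+U_3(z)$. Under the hypothesis of (i), we claim that

$$
\|P_\lambda(U'-z^2T)P_{\lambda'}\|_*\le C|z|^2M^2\bar\lambda^{16\kappa}.\tag{13}
$$

For any $L\ge8\bar\lambda$, the Fourier supports give

$$
P_\lambda TP_{\lambda'}=P_\lambda U^\downarrow GE_LU^\uparrow P_{\lambda'}+P_\lambda UG(1-E_L)UP_{\lambda'}.\tag{14}
$$

Take $L=\Theta(2\bar\lambda)^8$. In the first term, expand $E_L=\sum_{\eta\le L}P_\eta$. Only $\eta\ge c\bar\lambda$ contributes, and each such $\eta$ contributes at most $CR^2\eta^{2\kappa}$. The total is at most $CR^2L^{2\kappa}$.

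The second term vanishes unless $L\le N$, and in that case $s\le L$. Write $G=G_1+(1-s)GG_1$. The part containing $G_1$ is $P_\lambda X_LP_{\lambda'}$, which is bounded by $C$ by (9). The other part is bounded by

$$
C\sum_{\eta>L}R^2\eta^{1+2\kappa}s\,\eta^{-2}\le CR^2L^{2\kappa}.
$$

If $N\ge L$, the block of $U_2$ is bounded by $C$, by (9). If $N<L$, then $\|U_2\|_*\le C\epsilon\|A\|_\infty^2\le CR^2L^{2\kappa}$.

Finally, $|z|R\le CN^{2/5}$. By (5) we have $\epsilon|z|\|A\|_\infty\le C$, and

$$
\|U_3(z)\|_*\le C\epsilon^2|z|^3\|A\|_\infty^3\le C|z|^2R^2N^{-1/10+3\kappa}.\tag{15}
$$

Since $R^2L^{2\kappa}\le CM^2\bar\lambda^{16\kappa}$, this proves (13).

*Step 2: inversion.* Define

$$
[B]_{b,a}=\sum_{\lambda,\lambda'}(\lambda/\sigma)^b(\lambda'/\sigma)^{-a}\|P_\lambda BP_{\lambda'}\|_* .
$$

For indices in $[0,1]$ we have $[BB']_{b,a}\le C[B]_{b,d}[B']_{d,a}$. Also $[B]_{b,a}$ is increasing in $b$ and decreasing in $a$.

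Take $\alpha=2/5$ and $\beta=3/5$. Summing geometric series in the block bounds gives

$$
[zGU^\uparrow]_{\alpha,\alpha}+[zGU^\downarrow]_{\beta,\beta}\le C|z|R\sigma^{-1/2+\kappa}\le Cc_0,
$$

$$
[G(U'-z^2T)]_{\beta,\alpha}\le C|z|^2M^2\sigma^{-1+16\kappa}\le Cc_0^2,\qquad[G]_{\beta,0}\le C/s .
$$

The series converge because $\alpha<\frac12-\kappa$, $\beta>\frac12+\kappa$ and $16\kappa<\min(\alpha,1-\beta)$.

For small $c_0$, the operator $\Gamma=(1+zGU^\uparrow)^{-1}$ exists as a Neumann series. Using $\Gamma=1-zGU^\uparrow\Gamma$, we find

$$
G(H(zA)+s)\Gamma=1+zGU^\downarrow+G(U'-z^2T)\Gamma .
$$

The right side is $1$ plus an operator that is small in $[\cdot]_{\beta,\beta}$. Hence

$$
S_s(zA)=\Gamma\big[1+zGU^\downarrow+G(U'-z^2T)\Gamma\big]^{-1}G,\tag{16}
$$

and $[S_s(zA)]_{\alpha,0}\le C/s$. Since $3\theta<\alpha$, Bernstein's inequality gives (i).

*Step 3: proof of (ii).* Choose a dyadic $s_0\le CM^{5/2}$ with $M\le c_0s_0^{2/5}$.

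If $\min(s,N)\ge s_0$, apply (i) with $z=1$. If $N<s_0$, use $\|S_s\|_{1\to\infty}\le N^3/s$.

In the remaining case, $s<s_0\le N$, use

$$
S_s=\sum_{n=0}^7(s_0-s)^nS_{s_0}^{n+1}+(s_0-s)^8S_{s_0}^4S_sS_{s_0}^4 .
$$

By (i), $S_{s_0}^4$ maps $L^1\to L^2$ and $L^2\to L^\infty$ with norm at most $Cs_0^{-5/2}$. Every term therefore has $q\to q'$ norm at most $Cs_0^3/s\le CM^8/s$.

Lastly, $S_1$ is normal, so

$$
\|S_1\|_{\mathcal S_8}^8=\|S_1^4\|_{\mathcal S_2}^2\le C\|S_1^4\|_{2\to\infty}^2\le CM^{64}.\qquad∎
$$

**Lemma 6.** *For an admissible sequence and each $s\ge1$, $S_s(A_N)$ converges in $\mathcal S_8$ in probability. For a null sequence the limit is $(H_*+s)^{-1}$, where*

$$
H_*=-i\gamma_5(\gamma\cdot\partial+m+\delta m).
$$

*Proof.* Fix $M_0$ and a dyadic $s_0$ with $M_0\le c_0s_0^{2/5}$. Take $N,N'\ge s_0$, and work on the event where $M(A_N)\le M_0$ and $M(A_{N'})\le M_0$. By Lemma 4(i), its complement has probability at most $C/M_0$.

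Apply (16) with $z=1$ and $s=s_0$. Regard its ingredients as maps between Sobolev spaces:

$$
GU^\uparrow:\mathcal H^\alpha\to\mathcal H^\alpha,\quad GU^\downarrow:\mathcal H^\beta\to\mathcal H^\beta,\quad G(U'-T):\mathcal H^\alpha\to\mathcal H^\beta,\quad G:L^2\to\mathcal H^\beta .
$$

By Step 2 above, their block expansions are dominated in operator norm by convergent series independent of $N$.

Each fixed block converges in probability, by Lemma 4(ii) and (15). To see this for $T$, use (14) with $L=8\bar\lambda$. It shows that $P_\lambda(T-UGU)P_{\lambda'}$ is a quadratic polynomial in a fixed finite set of modes of $A_N$, with convergent coefficients. For a null sequence this polynomial tends to zero.

The two inverses in (16) are uniformly bounded. By the resolvent identity, the difference $S_{s_0}(A_N)-S_{s_0}(A_{N'})$ therefore tends to zero in probability on our event, as an operator $L^2\to\mathcal H^\alpha$. The inclusion $\mathcal H^\alpha\subset L^2$ belongs to $\mathcal S_8$, because $8\alpha>3$. So the difference also tends to zero in $\mathcal S_8$.

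For general $s$, use $S_s=S_{s_0}[1+(s-s_0)S_{s_0}]^{-1}$. The inverse here equals $1+(s_0-s)S_s$, so it is uniformly bounded. Letting $M_0\to\infty$ shows that $S_s(A_N)$ is Cauchy in probability.

For a null sequence, the limit of (16) is $[1-iG\gamma_5\delta m]^{-1}G=(H_*+s_0)^{-1}$. ∎

## 7. The effective action

From now on, $A=A_N$ has the covariance (8) unless stated otherwise. Put

$$
W_t=V_t-\tfrac12(A,\Pi_NA)=\int_1^\infty w_{t,s}\,ds,\qquad w_{t,s}=(s-t)^7F_s-(s-1)^7F_s^{(2)},
$$

and $\overline W_t=W_t-\mathbb EW_t$. The vacuum counterterm is

$$
\mathcal E_N=\tfrac12\log\det(1+\mathsf C_N\Pi_N)+\mathbb EW_0 .\tag{17}
$$

**Lemma 7.** *For all real lattice fields $A,h$, and for $0\le t\le1\le s$,*

$$
|\partial_hw_{t,s}(A)|\le CM(A)^{83}s^{-6/5}\|h\|_{\mathcal H^1}.\tag{18}
$$

*Moreover, $\overline W_t(A_N)$ converges in $L^2(\mathbb P)$.*

*Proof. Step 1: a Ward identity.* We may assume that $h$ has only a $j$-component. Consider any complex background field at which $S=S_s$ exists. Then

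$$
\partial_hF_s=-8\operatorname{Tr}(S^9\dot H),\qquad\dot H=ig(hI_j^+-I_j^-h).
$$

Let $\omega(x)=e^{2\pi ix_j}$, $d=(e^{2\pi i\epsilon}-1)/\epsilon$ and $v=igh/(d\omega)$. The lattice gradient of $v$ satisfies $\|\nabla v\|_1\le C\|h\|_{\mathcal H^1}$. Direct computation gives

$$
[H,\omega]=d(\omega I_j^+-I_j^-\omega),\qquad\dot H=v[H,\omega]+d\,[v,I_j^-]\,\omega .
$$

Since $v$ and $\omega$ commute,

$$
0=-\operatorname{Tr}\big(v[S^8,\omega]\big)=\sum_{n=1}^8\operatorname{Tr}\big(vS^n[H,\omega]S^{9-n}\big).
$$

Subtracting this and using cyclicity of the trace, we obtain

$$
\begin{aligned}
8\operatorname{Tr}\big(S^9v[H,\omega]\big)&=\sum_{n=1}^8\operatorname{Tr}\big([S^n,v][H,\omega]S^{9-n}\big)\\
&=-\sum_{n=1}^8\sum_{a=1}^n\operatorname{Tr}\big([H,v]\,S^a\,[H,\omega]\,S^{10-a}\big).
\end{aligned}
$$

The commutator $[H,v]$ is a sum of difference quotients of $v$ multiplied by operators $I_l^\pm$. The commutator $[v,I_j^-]$ is $\epsilon$ times one such term. For any multiplication operator $u$ we have $|\operatorname{Tr}(uB)|\le C\|u\|_1\|B\|_{1\to\infty}$.

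At the backgrounds considered in Lemma 5, $\|I_l^\pm\|_*\le C$, and eight resolvents take $L^1$ to $L^\infty$. Note that $(s^{-10}+\epsilon s^{-9})\sigma^3\le2s^{-9}\sigma^2$.

Put $\phi(z)=(\partial_hF_s)(zA)$, $\varrho=c_0\sigma^{2/5}/M$ and $b=s^{-9}\sigma^2\|h\|_{\mathcal H^1}$. Lemma 5 gives

$$
|\phi(z)|\le Cb\quad(|z|\le\varrho),\qquad|\phi(1)|\le CM^{80}b .
$$

*Step 2: evenness.* The function $\phi$ is holomorphic in the disc $|z|\le\varrho$. It is odd, because $F_s$ is even. Also $\phi'(0)=\partial_hF_s^{(2)}(A)$. It follows that

$$
|\phi(1)|\le CM^{80}b\varrho^{-1},\qquad|\phi(1)-\phi'(0)|\le CM^{80}b\varrho^{-3}.
$$

For $\varrho\ge2$ these are Cauchy estimates. For $\varrho<2$ they follow from $|\phi(1)|\le CM^{80}b$ and $|\phi'(0)|\le Cb/\varrho$.

Now

$$
\partial_hw_{t,s}=\big[(s-t)^7-(s-1)^7\big]\phi(1)+(s-1)^7\big(\phi(1)-\phi'(0)\big).
$$

Since $\sigma\le s$, this is bounded by $CM^{83}(s^{-7/5}+s^{-6/5})\|h\|_{\mathcal H^1}$. This proves (18).

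*Step 3: convergence.* We have $\mathsf K_N(p)\le C\langle p\rangle^{-2}$. So the Poincaré inequality, (18) and Lemma 4(i) give

$$
\|w_{t,s}-\mathbb Ew_{t,s}\|_{L^2(\mathbb P)}\le Cs^{-6/5}.
$$

By dominated convergence it suffices to treat a fixed $s$.

The variable $F_s(A_N)$ converges in probability by Lemma 6, and it is bounded by $CM^{64}$. Hence it converges in $L^2(\mathbb P)$.

The variable $F_s^{(2)}-\mathbb EF_s^{(2)}$ lies in the second chaos, with kernel $\frac12\mathsf K_N^{1/2}\pi_s\mathsf K_N^{1/2}(p)$. By Lemma 3 this kernel converges pointwise and is $O(\langle p\rangle^{-2})$, which is square summable. So this variable also converges in $L^2(\mathbb P)$. ∎

## 8. Proof of the theorem

### 8.1 The densities

We have $(D+m_N)^{-1}=-iH^{-1}\gamma_5$. Define

$$
\mathcal D^f=\mathcal D_0\det\big[\langle f_a,-iH^{-1}\gamma_5f'_b\rangle\big],\qquad\rho_t=\chi\mathcal D_te^{-\overline W_t},\qquad\rho^f=\chi\mathcal D^fe^{-\overline W_0}.
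$$

By (6) and (8), the law of $A_N$ under $\rho_t\,d\mathbb P/\mathbb E\rho_t$ is $\nu_{N,t}$. Moreover,

$$
\Big\langle e^{A(J)}\prod_a\psi(f_a)\bar\psi(f'_a)\Big\rangle_N=\frac{\mathbb E[e^{A(J)}\rho^f]}{\mathbb E\rho_0},\qquad e^{\mathcal E_N}Z_N=\frac{\mathbb E\rho_0}{\mathcal D_0(0)}.\tag{19}
$$

The quantity $\mathcal D^f$ extends to a continuous function of $S=S_1\in\mathcal S_8$. To see this, note that $H^{-1}=(1-S)^{-1}S$, and put $B=\sum_az_a|{-i}S\gamma_5f'_a\rangle\langle f_a|$. Then $\mathcal D^f$ is the coefficient of $z_1\cdots z_n$ in

$$
{\det}_8(1-S)\det\big(1+(1-S)^{-1}B\big)={\det}_8(1-S+B)\exp\sum_{l=1}^7\frac1l\operatorname{Tr}\big[S^l-(S-B)^l\big].
$$

Every term under the trace contains the finite-rank operator $B$, so the right side is entire in $(S,z)$.

By Lemmas 6 and 7, $\rho^f$ and $\rho_0$ therefore converge in probability. It remains to prove uniform integrability, and to show that the limit of $\rho_0$ is not zero.

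### 8.2 Pointwise bounds

We have $\mathcal D_t=\prod_\zeta d_t(\zeta)$, where $\zeta\in i\mathbb R$ runs over the eigenvalues of $H$ and

$$
d_t(\zeta)=\Big|\frac{\zeta+t}{\zeta+1}\Big|\exp\operatorname{Re}\sum_{l=1}^7\frac1l\Big(\frac{1-t}{\zeta+1}\Big)^l .
$$

For $|\zeta|\ge1$ we have $d_1=1$ and $|\partial_t\log d_t|\le C|\zeta+1|^{-8}$. For $|\zeta|<1$ the exponent is bounded and Lipschitz in $t$, and $|\zeta+t|\ge\max(|\zeta|,t)$. In both cases, for $0<t\le1$,

$$
d_t(\zeta)\le e^{C|\zeta+1|^{-8}},\qquad d_0(\zeta)\max\Big(1,\frac t{|\zeta|}\Big)\le d_t(\zeta)\,e^{Ct|\zeta+1|^{-8}}.
$$

The $n\times n$ determinant in $\mathcal D^f$ is bounded by $\|f\|\,\|\wedge^nH^{-1}\|$. The last norm is the product of the $n$ largest values of $|\zeta|^{-1}$.

Put

$$
Y=C_1\Big(\|S_1\|_{\mathcal S_8}^8+\sum_{l=0}^7|\overline W_{l/7}|\Big).
$$

Since $\overline W_t$ is a polynomial of degree at most seven in $t$, these eight values control it and its derivative on $[0,1]$. For large $C_1$ we conclude that

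$$
\rho_t\le Ce^Y,\qquad|\rho^f|\le\|f\|\,t^{-n}\rho_t\,e^{tY}.
$$

Taking $t=1$ gives $|\rho^f|\le C\|f\|e^{2Y}$. Now fix $y\ge1$. Use $t=1/y$ when $Y\le y$, and the last bound when $Y>y$. This gives

$$
|\rho^f|\le C\|f\|\big(y^n\rho_{1/y}+e^{3Y-y}\big).\tag{20}
$$

This comparison with a twisted-mass theory lets us apply Corollary 2 to fermion insertions, even when $D+m_N$ is nearly singular.

### 8.3 Integrability on bounded sets

**Lemma 8.** *For $q,u\ge1$, we have $\mathbb E[e^{qY}1_{R\le u}]\le\exp(C_qu^{332})$.*

*Proof.* On $\{R\le2u\}$, for any $a>0$,

$$
aM^{166}\le a(2u)^{166}\Theta^{1/10}\le C_au^{332}+\Theta^{1/5}.
$$

By Lemma 4(i), it follows that

$$
\mathbb E\big[e^{aM^{166}}1_{R\le2u}\big]\le\exp(C_au^{332}).\tag{21}
$$

This handles the term $\|S_1\|_{\mathcal S_8}^8\le CM^{64}$. By Hölder's inequality it remains to treat $e^{\pm qW}$ for $W=\overline W_{l/7}$.

Let $A'$ be an independent copy of $A$, and put $A_\theta=A\sin\theta+A'\cos\theta$. For each $\theta$, the pair $(A_\theta,\dot A_\theta)$ has the same law as $(A,A')$. If $R(A)\le u$ and $R(A')\le u$, then $R(A_\theta)\le2u$. Also

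$$
W(A)-W(A')=\int_0^{\pi/2}\partial_{\dot A_\theta}W(A_\theta)\,d\theta .
$$

Apply Jensen's inequality in $\theta$. Then integrate the Gaussian variable $\dot A_\theta$, using (18). The result is

$$
\mathbb E\big[e^{\pm q(W(A)-W(A'))}1_{R(A)\le u}1_{R(A')\le u}\big]\le\mathbb E\big[e^{Cq^2M^{166}}1_{R\le2u}\big].
$$

We may assume that $u$ is large. Then the event $\{R(A')\le u,\ |W(A')|\le u\}$ has probability at least $1/2$, uniformly in $N$, by Lemma 7. So the left side is at least $\frac12e^{-qu}\,\mathbb E[e^{\pm qW}1_{R\le u}]$. Now apply (21). ∎

### 8.4 Uniform integrability

By Corollary 2 there is a constant $u_*$ with $\mathbb E\rho_t\le2\,\mathbb E[\rho_t1_{R\le u_*}]$. Lemma 8 then gives $\mathbb E\rho_t\le C$, uniformly in $N$ and $t\in(0,1]$. Applying Corollary 2 again,

$$
\mathbb E[\rho_t1_{R>u}]\le Ce^{-cu^2}.
$$

Use (20) with $y=C_2u^{332}$, where $C_2$ is large. By Lemma 8,

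$$
\mathbb E\big[|\rho^f|1_{u<R\le2u}\big]\le C\|f\|\big(y^ne^{-cu^2}+e^{Cu^{332}-y}\big)\le C_n\|f\|e^{-c'u^2},
$$

with $c'>0$ independent of $n$.

By (5), $|A(J)|\le CR\|J\|_{\mathcal H^1}$. Summing over dyadic $u$ shows that

$$
\mathbb E|e^{A(J)}\rho^f|\le C_n\|f\|\exp(C\|J\|_{\mathcal H^1}^2).\tag{22}
$$

It also shows that the contribution of $\{R>u\}$ tends to zero as $u\to\infty$, uniformly in $N$. On $\{R\le u\}$, the integrand is bounded in $L^2(\mathbb P)$ by Lemma 8.

Thus $e^{A(J)}\rho^f$ is uniformly integrable. The fields $A_N$ converge in $L^2(\mathbb P;\mathcal H^{-1})$ to $A_\infty=\mathsf K_\infty^{1/2}\xi$. Together with §8.1, this shows that $e^{A(J)}\rho^f$ converges in $L^1(\mathbb P)$. In particular, $\rho_0$ converges in $L^1(\mathbb P)$ to some $\rho\ge0$.

### 8.5 The limit is not zero

Suppose that $\rho=0$ almost surely. Since $\overline W_0$ has a finite limit, $(\chi\mathcal D_0)(A_N)\to0$ in probability.

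For $\Lambda\ge1$, let $A_N^\Lambda$ be obtained from $A_N$ by multiplying the modes with $|p|\le\Lambda$ by $1/\Lambda$. Its law has a density with respect to the law of $A_N$, and this density is bounded by a constant depending only on $\Lambda$. Hence $(\chi\mathcal D_0)(A_N^\Lambda)\to0$ in probability for each fixed $\Lambda$.

By a diagonal argument, the same holds along some sequence $\Lambda_N\to\infty$ with $\Lambda_N=o(N)$. But $A_N^{\Lambda_N}$ is a null sequence. By Lemma 6,

$$
(\chi\mathcal D_0)(A_N^{\Lambda_N})\to\chi(0)\,{\det}_8\big(1-(H_*+1)^{-1}\big).
$$

The eigenvalues of $H_*$ are $\pm i\sqrt{k^2+(m+\delta m)^2}$, and $k\ne0$ by antiperiodicity. So this limit is nonzero, a contradiction. Therefore $\mathbb E\rho>0$.

### 8.6 Conclusion

The convergence and the bound in (a) follow from (19), (22) and §§8.4–8.5. Convergence of the derivatives in $J$ follows from Vitali's theorem.

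By (3), $G_1$ converges in $\mathcal S_8$. So $\mathcal D_0(0)$ converges, and its limit is positive by antiperiodicity. Now (19) gives (b).

For (c), the measures $\nu_N$ converge weakly to the law of $A_\infty$ under $\rho\,d\mathbb P/\mathbb E\rho$. This law is absolutely continuous with respect to the Gaussian measure of covariance $\mathsf K_\infty=(\mathsf C_\infty^{-1}+\Pi_\infty)^{-1}$.

By Lemma 3, $|\mathsf C_\infty(p)\Pi_\infty(p)|\ge c/|p|$ for large $p$. So $\mathsf C_\infty\Pi_\infty$ is not Hilbert–Schmidt. By the Feldman–Hájek theorem, the Gaussian measures with covariances $\mathsf K_\infty$ and $\mathsf C_\infty$ are mutually singular. The free photon measure is absolutely continuous with respect to the latter, which proves (c). ∎
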